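# Anderson localization at all guided frequencies in reciprocal crystal waveguides

Claude

*Autonomous unpublished manuscript*

**Abstract.** Line defects and interfaces in photonic and phononic crystals carry waves at frequencies in a bandgap of the bulk. We prove that, in two dimensions, disorder localizes these waves in every waveguide with real scalar coefficients. One circular inclusion per period is given a random position and size and, for acoustic waves, a random compressibility. The whole spectrum in the bandgap is then pure point, with exponentially decaying eigenfunctions. The disorder may be arbitrarily weak, and nothing is assumed about the number or dispersion of the guided modes, so valley-Hall interfaces are included. The proof represents one altered inclusion by a fictitious source and continues its size analytically to zero.

**Mathematics Subject Classification.** 82B44, 47B80, 78A50.

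**Keywords.** Anderson localization, crystal waveguide, fictitious source, backscattering, Wegner estimate.

## 1. Introduction

A crystal with a bandgap becomes a waveguide when one row of its inclusions is altered, or when it is joined to another crystal with the same gap. For bubbly crystals, guided modes of the first kind were constructed in [6]. Fabricated waveguides are never exactly periodic, and small errors are observed to trap the guided wave [22]. Valley-Hall interfaces were designed to avoid this, yet strong backscattering has been measured in them too [19]. This raises the question whether any waveguide made of reciprocal materials stays transparent under weak disorder.

Localization near spectral edges is known for classical waves [11], for random surface potentials [15], and for capacitance models of resonator crystals [5]. Results away from edges concern more special structures: the line [8], discrete strips [17], and surface states of the discrete Laplacian on a half-plane [14]. Discrete chains of resonators with long-range interactions are studied in [3, 7].

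A crystal waveguide presents three further difficulties. Its cross-section is unbounded, so no finite matrix propagates all solutions. It may have many channels with unknown dispersion. Finally, the disorder moves interfaces rather than multiplying a potential. We know of no earlier proof of localization throughout the gap for such a structure.

The purpose of this paper is to give one. Our starting point is the work of Ammari, Fitzpatrick, Hiltunen and Yu [4] on a crystal with one resized bubble. Following [23], they replace the defect by a fictitious source in the periodic medium and invert the periodic operator by the Floquet transform. We use this device at frequencies where the periodic medium propagates. There it assigns to the defect a finite transfer matrix, which depends analytically on its position and size.

Among the periodic waveguides that the disorder can produce, we choose one with the fewest propagating modes. Minimality forces every defect to be reflectionless, including a very small one placed anywhere. Reciprocity and unique continuation then show that there are no propagating modes at all. The random waveguide therefore contains long opaque stretches, and these lead to localization.

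The use of such barriers goes back to Simon and Spencer [20]; see also [7, 14]. Passing from the support of a distribution to its analytic closure is an idea of Goldsheid and Margulis [12]. The probabilistic part adapts fractional moments [1], Wegner estimates based on monotonicity and spectral shift [13, 21], and two-box arguments [9, 10].

Section 2 describes the model and recalls the Floquet theory we need. Section 3 studies a waveguide with one defect and constructs the barriers. Section 4 proves localization (Theorem 1), and Section 5 discusses what remains open.

## 2. Preliminaries

### 2.1. The waveguide and the disorder

We consider $H=-b^{-1}\nabla\cdot a\nabla$ in $L^2(\mathbb R^2,b\,dx)$. The spectral parameter $\lambda$ is the squared frequency.

The background coefficients $a_0,b_0$ are real, measurable, bounded above and below by positive constants, and $1$-periodic in $x_1$. In each of the half-planes $\pm x_2>h_0$ they coincide with those of a doubly periodic crystal. The two crystals may differ. We fix an open interval $I\subset(0,\infty)$ that contains no spectrum of either crystal.

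Let $O$ be an open disk with closure in $\{|x_1|<1/2\}$, on which $a_0=b_0=1$. Put $O_n=O+(n,0)$. In $O_n$ we place a disk of centre $c_n+(n,0)$ and radius $r_n$, in which $a=\alpha$ and $b=\beta_n$. We treat two cases.

* **Dielectric case.** The numbers $\alpha>0$ and $\beta_n=\beta>0$ are fixed, and exactly one of them differs from $1$. These are the TE and TM polarizations. We set $\theta_n=(c_n,r_n)$.
* **Acoustic case.** The number $\alpha>0$ is fixed and arbitrary, and $\theta_n=(c_n,r_n,\beta_n)$.

Let $\Theta$ be the open convex set of parameters for which $r>0$, $\beta>0$ and the closed disk lies in $O$. The $\theta_n$ are independent, with a common law $\mu$ that has a bounded density and compact support in $\Theta$. We fix a compact convex neighbourhood $\Theta_0\subset\Theta$ of $\operatorname{supp}\mu$.

### 2.2. Cut-offs and standard facts

For $\lambda\in I$ write $K=-\nabla\cdot a\nabla-\lambda b$ and $G=K^{-1}$. A *solution* is a function $u\in H^1_{\rm loc}$ with $Ku=0$. Unmarked norms of functions are those of $L^2(dx)$.

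Let $\chi_n$ be the indicator of the strip $n\le x_1<n+1$, and put $m_u(n)=\|\chi_nu\|$. Let $\eta_n(x_1)$ be a smooth cut-off that falls from $1$ to $0$ near $x_1=n+\frac12$, between $\overline{O_n}$ and $\overline{O_{n+1}}$. If $u$ is a solution in this strip, Caccioppoli's inequality gives
$$\|[K,\eta_n]u\|_{H^{-1}}\le Cm_u(n).\tag{1}$$

We use three standard facts.

**(F1)** If $\lambda$ stays away from $\sigma(H)$, then $e^{\phi}Ge^{-\phi}:H^{-1}\to H^1$ is bounded for Lipschitz $\phi$ with small gradient (Combes–Thomas; see [11, 21]). Applied to the two crystals, this shows that polynomially bounded solutions decay exponentially in $|x_2|$, uniformly in the inclusions.

**(F2)** A solution on a connected open subset of the plane that vanishes on an open set vanishes identically [2].

**(F3)** Nearby inclusions are mapped to one another by
$$x\mapsto x+\zeta(x)\big[c'-c+(r'/r-1)(x-c)\big],$$
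where $\zeta\in C_c^\infty(O)$ equals $1$ near the inclusion. After this change of variables, $K:H^1\to H^{-1}$ depends analytically on the parameters. In particular, a spectral gap survives uniformly small changes of all the $\theta_n$.

### 2.3. Periodic waveguides

Let $\theta=(\theta_n)$ have period $p$. Its Floquet operators have discrete spectrum in $I$, described by countably many real-analytic branches $\lambda_i(k)$ [18]. Call $\lambda$ *regular* if it is neither a critical value of a branch nor the value at a crossing of two different branches. All but countably many $\lambda$ are regular.

Let $\mathcal V=\mathcal V(\theta)$ be the space of solutions with $\sup_nm_u(n)<\infty$, and let $Tu=u(\cdot+(p,0))$. For two solutions, the flux
$$Q(u,v)=i\int a\nabla\eta_n\cdot(u\nabla\bar v-\bar v\nabla u)\,dx$$
does not depend on $n$.

**Lemma 1.** *Let $\lambda$ be regular.*

*(i) For some $\tau>0$, the operator $K:e^{\pm\tau x_1}H^1\to e^{\pm\tau x_1}H^{-1}$ has a bounded inverse $G_\pm$. If $f$ is supported in the $n$-th strip, then $Rf:=G_+f-G_-f$ belongs to $\mathcal V$, and*
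$$\|Rf\|_{\mathcal V}\le C\|f\|_{H^{-1}},\qquad m_{G_\pm f}(j)\le Ce^{\pm\tau(j-n)}\|f\|_{H^{-1}}.$$

*(ii) The space $\mathcal V$ is finite-dimensional and is spanned by Bloch modes with real $k$. It is zero only if $\lambda\notin\sigma(H)$.*

*(iii) The eigenspaces of $T$ are $Q$-orthogonal, and $Q$ is definite on each. If $\mathcal V_\pm$ is the sum of those where $\pm Q>0$, then complex conjugation maps $\mathcal V_+$ onto $\mathcal V_-$.*

*Proof.* In a thin complex strip about the real axis, the inverse of the Floquet operator has finitely many poles modulo periodicity, all real and simple. Integration along the two edges of the strip gives $G_\pm$. Their difference is the sum of the residues, whose ranges consist of Bloch modes. This proves (i).

For $u\in\mathcal V$ and $f_n=[K,\eta_n]u$ we have
$$(\eta_B-\eta_A)u=G_+f_B-G_-f_A-Rf_A.$$
Letting $A\to-\infty$ and $B\to\infty$ proves (ii).

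The form $Q$ is $T$-invariant. On the modes belonging to one value of $k$ it is a nonzero multiple of $\lambda_i'(k)$ times the inner product. Finally $Q(\bar v,\bar v)=-Q(v,v)$. ∎

We equip $\mathcal V$ with a $T$-invariant Hermitian norm. It is equivalent to the maximum of $m_v$ over any window of a sufficiently large fixed length.

## 3. Waveguides with a defect

Let $\Sigma$ be a countable dense subset of $\operatorname{supp}\mu$, and let $\mathcal C$ be the countable set of periodic sequences with values in $\Sigma$. Let $\mathcal E_0\subset I$ consist of:

* the values that fail to be regular for some $\theta\in\mathcal C$ and some period of $\theta$;
* the eigenvalues of the waveguides obtained from some $\theta\in\mathcal C$ by deleting the inclusion in $O_1$.

This set is countable. Throughout this section we fix $\lambda\in I\setminus\mathcal E_0$ and **choose $\theta\in\mathcal C$ that minimizes $\dim\mathcal V(\theta)$**. The symbols $K,\mathcal V,T$ refer to this $\theta$.

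### 3.1. The effective source and the transfer matrix

Replace $\theta_1$ by $\vartheta\in\Theta$, and let $K_\vartheta$ be the resulting operator. Call $\vartheta$ *admissible* if $K_\vartheta$ is invertible on $e^{\tau x_1}H^1$. As in [4], we represent the defect by a source $f$ in the periodic waveguide, supported in $O_1$. For $v\in\mathcal V$ it is determined by
$$\big(1+(K_\vartheta-K)G_+\big)f=-(K_\vartheta-K)v .$$
The function
$$u_\vartheta[v]=v+G_+f=M(\vartheta)v+G_-f,\qquad M(\vartheta)v:=v+Rf,\tag{2}$$
solves $K_\vartheta u=0$. It approaches $v$ on the left and $M(\vartheta)v$ on the right. By conservation of flux, the transfer matrix $M(\vartheta)$ preserves $Q$.

The operator $K_\vartheta$ is elliptic and agrees with $K$ outside a compact set, so it is Fredholm. The value $\theta_1$ is admissible, with $M(\theta_1)=1$, and $\Theta$ is connected. By (F3) and the analytic Fredholm theorem, the admissible values form an open dense subset of $\Theta$, and $M$ is locally a quotient of real-analytic functions.

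Suppose $u$ solves $K_\vartheta u=0$ between the strips $A<0$ and $B>1$. Then there is $v\in\mathcal V$, linear in $u$, with $\|v\|\le Cm_u(A)$ and
$$m_{u-u_\vartheta[v]}(j)\le C\big(e^{-\tau(j-A)}+e^{-\tau|A|}+e^{-\tau(B-j)}\big)\big(m_u(A)+m_u(B)\big)\tag{3}$$
for $A<j<B$. Indeed, with $f_n=[K,\eta_n]u$ we have $(\eta_B-\eta_A)u=K_\vartheta^{-1}(f_B-f_A)$. The weighted bound on $K_\vartheta^{-1}$ controls the contribution of $f_B$. For $f_A$, use
$$K_\vartheta^{-1}f_A=\big(1-K_\vartheta^{-1}(K_\vartheta-K)\big)(Rf_A+G_-f_A)$$
and take $v=-Rf_A$. The remaining terms are bounded by Lemma 1(i) and (1), since $K_\vartheta^{-1}$ maps sources in $O_1$ to functions with bounded $m$.

### 3.2. Sparse arrays of defects

Let $\mathcal G$ be the semigroup generated by $T$ and the matrices $M(\vartheta)$ with $\vartheta\in\Sigma$ admissible.

**Lemma 2.** *Every eigenvalue of every $g\in\mathcal G$ has modulus one.*

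*Proof.* Write $g=g_k\cdots g_1$ with $g_i=T^{n_i}M(\vartheta_i)$, and extend these data periodically in $i$. Let $D\to\infty$ along integers for which $T^D\to1$. Place the defect $\vartheta_i$ in $O_{z_i+1}$, where $z_1=0$ and $z_{i+1}-z_i=p(D+n_i)$. The resulting waveguide $\theta^D$ belongs to $\mathcal C$.

Let $u\in\mathcal V(\theta^D)$, and let $m_i$ be the maximum of $m_u(j)$ over $|j-z_i|\le2pD/3$. Apply (3) around the $i$-th defect, with $A$ and $B$ next to its two neighbours. This gives vectors $v_i\in\mathcal V$, linear in $u$. Comparing the approximations where two zones overlap, we obtain
$$m_i\le C\|v_i\|+o(1)(m_{i-1}+m_{i+1}),\qquad \|v_{i+1}-g_iv_i\|\le o(1)\sum_{l=i-1}^{i+2}m_l .$$

Choose $\kappa>2\max_i\|g_i^{\pm1}\|$ and put $N(u)=\sup_i\kappa^{-|i|}m_i$. Iterating the second inequality and inserting the result in the first gives
$$N(u)\le C\|v_1\|+o(1)N(u).$$
For large $D$ the map $u\mapsto v_1$ is therefore injective, and $v_{k+1}=gv_1+o(1)\|v_1\|$.

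By minimality of $\dim\mathcal V$, this map is bijective. It conjugates translation by one period of $\theta^D$ to a matrix $g+o(1)$. That translation preserves $\sup_jm_u(j)$, so its eigenvalues have modulus one. Let $D\to\infty$. ∎

**Lemma 3.** *The matrices $M(\vartheta)$ are bounded uniformly over all admissible $\vartheta\in\Theta$, and they preserve $\mathcal V_+$.*

*Proof.* A $\mathcal G$-invariant subspace is $T$-invariant, so $Q$ is nondegenerate on it by Lemma 1(iii). Its $Q$-orthogonal complement is also invariant. Hence $\mathcal V$ is a direct sum of irreducible subspaces.

On each of them $\mathcal G$ spans all linear maps, by Burnside's theorem, and has bounded traces, by Lemma 2. Thus $\mathcal G$ is bounded. Since it preserves $Q$, its closure is a compact group, which preserves some positive Hermitian form $S$.

By continuity, $M(\vartheta)^*SM(\vartheta)=S$ for all $\vartheta\in\operatorname{supp}\mu$ near $\theta_1$. These points form a set of positive Lebesgue measure. By analytic continuation the identity holds for every admissible $\vartheta$, which gives the bound.

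It follows that $T$ and all $M(\vartheta)$ commute with $S^{-1}Q$. The positive spectral subspace of $S^{-1}Q$ is $T$-invariant and maximal $Q$-positive. It therefore equals $\mathcal V_+$. ∎

### 3.3. Shrinking the defect

**Proposition 1.** *For every $\lambda\in I\setminus\mathcal E_0$ there is a periodic sequence with values in $\operatorname{supp}\mu$ whose waveguide has no spectrum at $\lambda$.*

*Proof.* We show that $\mathcal V=0$. Otherwise Lemma 1(iii) provides a nonzero $v\in\mathcal V_+$.

Fix $c\in O$ and, in the acoustic case, $\beta>0$. Choose admissible $\vartheta_k$ whose centres tend to $c$, whose radii tend to $0$, and whose values $\beta_k$ tend to $\beta$. Put $u_k=u_{\vartheta_k}[v]$ and $s_k=1+m_{u_k}(0)+m_{u_k}(1)$. Cutting off (2) with $\eta_0$ and with $1-\eta_1$, and using Lemma 3, gives
$$m_{u_k-v}(j)\le Cs_ke^{-\tau|j|}\quad(j<0),\qquad m_{u_k-M(\vartheta_k)v}(j)\le Cs_ke^{-\tau j}\quad(j>1).$$

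Suppose $s_k\to\infty$ along a subsequence. By local compactness and (F1), a subsequence of $u_k/s_k$ then converges to a nonzero $L^2$ solution for the waveguide with the inclusion deleted. This is excluded by $\lambda\notin\mathcal E_0$.

So $s_k$ is bounded. Every limit point $u$ of $u_k$ is a solution for the waveguide with the inclusion deleted. It approaches $v$ on the left and an element of $\mathcal V_+$ on the right. The difference of two such solutions has zero flux, so it decays on both sides and vanishes. Hence $u_k\to u$, and $u$ does not depend on $c$ or $\beta$.

Now we use reciprocity. At both ends $u_k$ approaches $\mathcal V_+$ and $\bar u$ approaches $\mathcal V_-$. Thus $Q(u_k,\bar u)$ vanishes at both ends. Green's formula gives, on the small inclusion $D_k$,
$$\int_{D_k}\big[(\alpha-1)\nabla u_k\cdot\nabla u-\lambda(\beta_k-1)u_ku\big]dx=0,$$
with no complex conjugates.

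Let $x=c+(1,0)$. Separation of variables about the centre of $D_k$ shows that, in mean square over $D_k$, we have $u_k\to u(x)$ and $\nabla u_k\to\frac2{\alpha+1}\nabla u(x)$. Dividing by $|D_k|$, and recalling that $c$ was arbitrary, we find
$$\frac{2(\alpha-1)}{\alpha+1}\,\nabla u\cdot\nabla u=\lambda(\beta-1)u^2\quad\text{in }O_1 .\tag{4}$$

In the acoustic case $\beta$ is arbitrary, so $u=0$ in $O_1$. The same holds if $\alpha=1\ne\beta$. If $\beta=1\ne\alpha$, then $\partial_zu\,\partial_{\bar z}u=0$. By analyticity one factor vanishes identically, so $\lambda u=-\Delta u=0$ in $O_1$.

In all cases (F2) gives $u\equiv0$, which contradicts $v\neq0$. ∎

Let $\mathcal E$ be the set of $\lambda\in I$ for which the conclusion of Proposition 1 fails. It is countable and closed in $I$.

## 4. Localized modes

### 4.1. Two estimates

Fix $\lambda_0\in I\setminus\mathcal E$ and a periodic sequence $\theta^0$ given by Proposition 1. By (F3) there are $\delta_0>0$ and a compact interval $J\subset I$, with $\lambda_0$ in its interior, with the following property. Whenever $\sup_n|\theta_n-\theta_n^0|\le\delta_0$, the spectrum stays at a fixed positive distance from $J$. All constants below are uniform in $\lambda\in J$.

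For $\Lambda\subset\mathbb Z$, let $H_\Lambda,K_\Lambda,G_\Lambda$ correspond to the parameters $\theta_n$ on $\Lambda$ and $\theta_n^0$ elsewhere. Put
$$g_\Lambda(y,z)=\|\chi_yG_\Lambda\chi_z\|,$$
with the value $\infty$ if $\lambda\in\sigma(H_\Lambda)$. Let $r_-$ be the smallest radius occurring in $\Theta_0$.

**Lemma 4.** *There are $\tau_1>0$ and a finite-rank orthogonal projection $P$ in $L^2(B(0,r_-))$, whose range involves finitely many angular modes, with the following property. Let $P_n$ be its translate to the centre of the $n$-th inclusion. Let $W=w_n$ on $|x_1-n|<\frac12$, where $0<w_n\le1$ and $|\log(w_{n+1}/w_n)|\le\tau_1$. Then, for parameters in $\Theta_0$ and $u\in H^1$,*
$$\|W^{1/2}u\|^2\le C\|W^{1/2}K_\Lambda u\|^2+C\sum_{n\in\Lambda}w_n\|P_nu\|^2.\tag{5}$$
*The same holds for convex combinations of two operators $K_\Lambda$ with the same centres.*

*Proof.* Let $O'\Subset O$ be a disk containing all inclusions allowed by $\Theta_0$. Regard $(K_\emptyset-K_\Lambda)u$ as a source in the periodic waveguide. Then (F1) gives (5) with $\|u\|_{H^1(O_n')}$ in place of $\|P_nu\|$.

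It remains to see that for every $\varepsilon>0$ there are $P$ and $C$ such that
$$\|u\|_{H^1(O_n')}\le\varepsilon\|u\|_{L^2(O_n)}+C\big(\|P_nu\|+\|K_\Lambda u\|_{L^2(O_n)}\big).$$
If not, take projections increasing to the identity and counterexamples normalized in $H^1(O_n')$. A subsequence converges locally in $L^2$ to a solution that vanishes on a disk, hence to zero by (F2). Caccioppoli's inequality contradicts the normalization. For small $\varepsilon$ the first term can be absorbed. ∎

Apply (5) with $W=1$ to spectral subspaces of short intervals. It follows that $H_\Lambda$ has at most $C|\Lambda|$ eigenvalues in $J$.

The next lemma is proved in Section 4.4.

**Lemma 5.** *Let $L\ge\max(2,|\Lambda|)$. Let $\theta_n$, $n\in\Lambda$, be independent, with uniformly bounded densities supported in $\operatorname{supp}\mu$. For $y,z\in\mathbb Z$ put*
$$w_n=\max\big(e^{-\tau_1|n-y|},\,e^{-\tau_1|n-z|},\,L^{-3}\big).$$
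*Then, for $0<\varepsilon<1$,*
$$\mathbb P\big(\|W^{1/2}G_\Lambda W^{1/2}\|>1/\varepsilon\big)\le C\varepsilon^{1/3}\log(L/\varepsilon).$$

Write $\|X\|_s=(\mathbb E X^s)^{1/s}$. Since $W\ge L^{-3}$, and $W\ge c$ on the strips $y$ and $z$, Lemma 5 implies
$$\|g_\Lambda(y,z)\|_{1/4}\le C(\log L)^4,\qquad \mathbb P\big(\operatorname{dist}(\lambda,\sigma(H_\Lambda))\le\delta\big)\le CL^2\delta^{1/4}.\tag{6}$$

### 4.2. Decay of the resolvent

Let $y<z<y'$, and let $\Lambda'$ be $\Lambda$ or $\Lambda\cap(-\infty,z]$. We have
$$\eta_zG_\Lambda=G_{\Lambda'}\eta_z+G_{\Lambda'}[K,\eta_z]G_\Lambda .$$
Caccioppoli's inequality, applied on both sides of the commutator, gives
$$g_\Lambda(y,y')\le Cg_{\Lambda'}(y,z)\,g_\Lambda(z,y').\tag{7}$$
The mirror inequality holds with $\Lambda\cap(z,\infty)$ in the second factor.

Put $\gamma(y,n)=g_{(y,y+n]}(y,y+n)$ and $s_k=1/(8+4k)$. For a large integer $L$, define
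$$N_k=\sup\big\{\|\gamma(y,n)\|_{s_k}:\ y\in\mathbb Z,\ \lambda\in J,\ 2^kL\le n+1\le2^{k+1}L\big\}.$$

*The first scale.* Condition on the indicators of the events $|\theta_j-\theta_j^0|<\delta_0$. The parameters remain independent with uniformly bounded densities, so (6) holds conditionally.

Take $\ell=\lfloor c\log L\rfloor$ with $c$ small. Except with probability $e^{-L^{1/3}}$, all these events occur on some window $|j-z|\le\ell+1$ inside $(y+1,y+n-1)$. Choose $z$ as a function of the indicators. On this window the waveguide agrees with one that has a gap at $\lambda$. Therefore (F1) and (7) give, with $\Lambda=(y,y+n]$,
$$\gamma(y,n)\le Ce^{-c\ell}g_\Lambda(y,z)\big(g_\Lambda(z-\ell,y+n)+g_\Lambda(z+\ell,y+n)\big).$$
The Cauchy–Schwarz inequality and (6) yield $N_0\le L^{-c'}$ for large $L$.

*Doubling the scale.* Write $n=n_1+n_2+1$ with $n_1,n_2$ as equal as possible. By (7) and its mirror,
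$$\gamma(y,n)\le C\gamma(y,n_1)\,g_{(y,y+n]}(y+n_1,y+n_1+1)\,\gamma(y+n_1+1,n_2).$$
The outer factors are independent. Since $1/s_{k+1}=1/s_k+4$, Hölder's inequality and (6) give
$$N_{k+1}\le C\big(\log(2^{k+2}L)\big)^4N_k^2 .$$
Hence $2^{-k}\log N_k\le\log N_0+C+4\log\log L$. We fix $L$ so large that the right side is at most $-1$.

For the box $\Lambda=(y-n,y+n]$ put
$$F_{y,n}(\lambda)=g_\Lambda(y,y-n)+g_\Lambda(y,y+n).$$
Chebyshev's inequality, (6) and (7) now give, for large $n$,
$$\mathbb P\big(F_{y,n}(\lambda)>e^{-cn}\big)\le p_n:=e^{-cn/\log n}.\tag{8}$$
Every solution $u$ for the full random waveguide with finite $m_u$ satisfies
$$m_u(y)\le CF_{y,n}(\lambda)\big(m_u(y-n)+m_u(y+n)\big).\tag{9}$$

### 4.3. The spectrum in the bandgap

Let $J_0$ be a compact interval in the interior of $J$. By (8) and Fubini's theorem, except with probability $Cp_n^{1/2}$, the set of $\lambda\in J$ where $F_{y,n}>e^{-cn}$ has measure at most $p_n^{1/2}$.

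Put $\delta=p_n^{1/3}$, and let $\lambda\in J_0$ be at distance at least $\delta$ from $\sigma(H_\Lambda)$. The functions $\chi_yG_\Lambda\chi_{y\pm n}$ are holomorphic and bounded by $C/\delta$ in the disk of radius $\delta/2$ about $\lambda$. They are at most $e^{-cn}$ on half of the interval $(\lambda-\delta/4,\lambda+\delta/4)$. The two-constants theorem gives $F_{y,n}(\lambda)\le e^{-c_1n}$.

Suppose this bound fails at the same $\lambda$ for two disjoint boxes. Outside the exceptional events, their operators then have eigenvalues in $J$ within $2\delta$ of each other. The two operators are independent, and each has at most $Cn$ eigenvalues in $J$. By (6), for $|y-z|\ge2n$,
$$\mathbb P\Big(\exists\lambda\in J_0:\ \min\big(F_{y,n}(\lambda),F_{z,n}(\lambda)\big)>e^{-c_1n}\Big)\le e^{-c_2n/\log n}.\tag{10}$$

*Point spectrum.* For spectrally almost every $\lambda$ there is a nonzero polynomially bounded solution $u$ [16]. By (F1), $m_u$ is finite and polynomially bounded. Choose $y$ with $m_u(y)>0$. By (9), $F_{y,n}(\lambda)>e^{-c_1n}$ for all large $n$.

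By (10) and the Borel–Cantelli lemma, almost surely and for all large $n$, we then have $F_{z,n}(\lambda)\le e^{-c_1n}$ whenever $2n\le|z-y|\le3n$. The null set does not depend on $\lambda\in J_0$. By (9), $m_u$ decays exponentially, and by (F1) so does $u$.

*Dynamics.* Let $\varphi_i$ be orthonormal eigenfunctions with eigenvalues in $J_0$. Lemma 4 with $\Lambda=\mathbb Z$ and $w_n=e^{-\tau_1|n-y|}$, together with Bessel's inequality, gives $\sum_im_{\varphi_i}(y)^2\le C$.

Take $n=\lfloor|y-z|/2\rfloor$. By (9) and Cauchy–Schwarz, $\sum_im_{\varphi_i}(y)m_{\varphi_i}(z)\le Ce^{-c_1n}$ outside the event in (10). On that event the sum is at most $C$.

*The exceptional frequencies.* We check that a fixed $\lambda\in I$ is almost surely not an eigenvalue. Freeze all parameters except $t=\beta_0$ in the acoustic case, or $t=r_0$ in the dielectric case. Real eigenfunctions for two values of $t$ satisfy
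$$\langle u_t,(K(t)-K(t'))u_{t'}\rangle=0,$$
and by (F2) they are nonzero in the inclusion.

In the acoustic case they are thus orthogonal in $L^2$ of the inclusion, so only countably many $t$ occur.

In the dielectric case, suppose uncountably many $t$ occur. By separability we can choose one outside any prescribed countable set, together with $t_k\to t$ such that $u_{t_k}\to u_t$ in $L^2(O)$. Separation of variables gives convergence of the traces from either side of the interface. Dividing the identity by $t_k-t$ gives
$$\int_{|x-c_0|=t}\Big[(\alpha-1)\big(|\partial_Tu_t|^2+\alpha|\partial_ru_t|^2\big)-\lambda(\beta-1)u_t^2\Big]=0,$$
with traces taken from inside and $\partial_T$ the tangential derivative. So $u_t$ or $\partial_ru_t$ vanishes on the circle. Then $t\sqrt{\lambda\beta/\alpha}$ is a zero of a Bessel function of integer order or of its derivative. This allows only countably many $t$, a contradiction.

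Countably many intervals $J_0$ cover $I\setminus\mathcal E$, and the countable set $\mathcal E$ carries no continuous spectrum. We have arrived at our main result.

**Theorem 1.** *Under the assumptions of Section 2.1, in both the dielectric and the acoustic case, the following hold.*

*(i) Almost surely the spectrum of $H$ in $I$ is pure point, and every eigenfunction with eigenvalue in $I$ decays exponentially.*

*(ii) There is a countable set $\mathcal E$, closed in $I$, such that for every compact $J\subset I\setminus\mathcal E$ there are $C,c>0$ with*
$$\mathbb E\sup_{|f|\le1}\|\chi_yf(H)\mathbf 1_J(H)\chi_z\|\le C\exp\Big(-\frac{c|y-z|}{\log(2+|y-z|)}\Big),\qquad y,z\in\mathbb Z .$$

**Remark 1.** The support of $\mu$ may be arbitrarily small. By the usual Weyl sequence argument, the guided bands of every periodic waveguide with parameters in $\operatorname{supp}\mu$ belong to the almost sure spectrum. The theorem says that these bands are localized throughout, not only near their edges.

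**Remark 2.** Reality of the coefficients enters through Lemma 1(iii) and the bilinear identity (4). This is where the proof stops for magneto-optic media, whose one-way edge modes are not expected to localize.

### 4.4. Proof of Lemma 5

We may assume that $\varepsilon$ is small. Let $\Omega=\bigcup_{n\in\Lambda}O_n$. Applying (5) twice, once to the adjoint, gives
$$\|W^{1/2}G_\Lambda W^{1/2}\|\le C+C\|W^{1/2}\mathbf 1_\Omega G_\Lambda\mathbf 1_\Omega W^{1/2}\|.$$

The Dirichlet problem outside $\Omega$ is not random and has discrete spectrum in $J$. By Fatou's lemma we may assume that $\lambda$ is not in that spectrum. Extend each $u\in H^1(\Omega)$ as a solution outside $\Omega$; this extension is compact into $L^2$. Then $q_\theta(u)=\langle u,K_\Lambda u\rangle$ is a closed semibounded form on $H^1(\Omega)$.

Let $\nu_i(\theta)$ be its eigenvalues relative to $\int_\Omega W|u|^2$, and put $\mathcal N(\theta,\nu)=\#\{i:\nu_i<\nu\}$. The extended eigenfunctions solve $K_\Lambda u=\nu_iW\mathbf 1_\Omega u$. It suffices to bound the probability that some $|\nu_i|<\varepsilon$.

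There is a unit vector $e$ in parameter space along which $K$ increases as a form. It decreases $\beta_n$ in the acoustic case, and changes $r_n$ in the appropriate direction in the dielectric case.

**Step 1: counting.** By (5) there is a small $\nu_0>0$ such that
$$\sum_{n\in\Lambda}w_n\|P_nu\|^2\ge c\|W^{1/2}u\|^2\tag{11}$$
on the span of the eigenfunctions with $|\nu_i|\le\nu_0$. Hence there are at most $CL$ such eigenvalues.

**Step 2: lifting.** Let $h_n=(C_1\varepsilon w_n)^{1/3}$, and obtain $\theta^+$ by adding $h_ne$ to each $\theta_n$, $n\in\Lambda$. Let $u$ be an eigenfunction of $(1-s)q_\theta+sq_{\theta^+}$, $0\le s\le1$, with $|\nu|\le\nu_0$. We claim that
$$q_{\theta^+}(u)-q_\theta(u)\ge c\sum_nh_n^3\|P_nu\|^2.\tag{12}$$

In the acoustic case the left side contains $\lambda h_n\int|u|^2$ over each inclusion, which suffices.

In the dielectric case it contains a positive multiple of $\int|u|^2$, or of $\int|\nabla u|^2$, over an annulus of width $h_n$. Consider one of the finitely many angular modes seen by $P_n$, with radial part $f$. Its Cauchy data at the inner radius of the annulus control its norm on the disk of radius $r_-$.

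Taylor's formula bounds $\int|f|^2$ over the annulus from below by $ch_n^3$ times the square of these data. The same bound follows for the gradient. For nonzero modes, use the angular derivative. For the zero mode, apply Taylor's formula to $f'$ and use $f''+f'/r=-\kappa^2f$, where $\kappa^2\ge c$ if $\nu_0$ is small. This proves (12).

By (11), (12) and the Hellmann–Feynman formula, eigenvalues in $[-\nu_0,\nu_0]$ rise with speed at least $4\varepsilon$ in $s$, provided $C_1$ is large. Therefore
$$\mathcal N(\theta^+,\nu)\le\mathcal N(\theta,\nu-4\varepsilon),\qquad\varepsilon\le\nu\le2\varepsilon.\tag{13}$$

**Step 3: changing one inclusion.** Let $\theta,\theta'$ have values in $\Theta_0$ and differ only at $n$, in the direction $\pm e$. We claim that, for $|\nu|\le\nu_0$,
$$\mathcal N(\theta',\nu)\le\mathcal N(\theta,\nu+\varepsilon/L)+C\log(L/\varepsilon).\tag{14}$$

Let $B$ be the largest disk in $O_n$ concentric with the inclusion. Take a subspace of dimension $\mathcal N(\theta',\nu)$ on which $q'=q_{\theta'}-\nu W$ is negative. In $B$, split each function into its angular modes of order at most $M$ and the rest.

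Require the low modes to vanish on $\partial B$ and to be orthogonal to the negative space of the Dirichlet problem for $q'$ in $B$. This imposes $O(M)$ linear conditions. The low modes then contribute nonnegatively to $q'$, and we delete them.

For large $M$ the form is coercive on the high modes. Replace each by the minimizer with the same trace on $\partial B$. The resulting function $\tilde u$ depends linearly on $u$ and satisfies $q'(\tilde u)\le q'(u)<0$, so this map is injective.

The two inclusions stay a fixed distance from $\partial B$. Because of the centrifugal term, the squared $H^1$ norm of $\tilde u$ on them is at most $Ce^{-cM}\|\tilde u\|_{L^2(B)}^2$. Replacing $\theta'$ by $\theta$ changes the form by at most a constant times this amount. Choose $M=C\log(L/\varepsilon)$, so that the change is at most $(\varepsilon w_n/L)\|\tilde u\|^2_{L^2(B)}$. This proves (14).

**Step 4: averaging.** Put
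$$\Phi(\theta)=\varepsilon^{-1}\int_\varepsilon^{2\varepsilon}\mathcal N(\theta,\nu)\,d\nu .$$
This function is nonincreasing along $e$ at each site. By (14) and Step 1, its oscillation along such a line is at most $C\log(L/\varepsilon)$.

If some $|\nu_i(\theta)|<\varepsilon$, then (13) gives $\Phi(\theta)-\Phi(\theta^+)\ge1$. Pass from $\theta$ to $\theta^+$ one site at a time, and at each site integrate first in the direction $e$. The densities are bounded and $\sum_{n\in\Lambda}w_n^{1/3}\le C$. Hence
$$\mathbb P\big(\exists i:|\nu_i|<\varepsilon\big)\le C\log(L/\varepsilon)\sum_{n\in\Lambda}h_n\le C\varepsilon^{1/3}\log(L/\varepsilon).\qquad∎$$

## 5. Concluding remarks

We have shown that arbitrarily weak disorder in one inclusion per period localizes every guided frequency of a reciprocal two-dimensional waveguide. The analysis of a single resized inclusion supplies the decisive step: a mode that no allowed defect can reflect would have to vanish identically.

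Several questions are not settled here. The argument gives no bound on the localization length, and the dynamical estimate omits a countable set of frequencies. Random centres are used in (4), and a random compressibility is used in the acoustic case, so bubbles with only a random radius are not covered. Singular distributions and the full Maxwell system also remain open.

## References

1. M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, *Comm. Math. Phys.* 157 (1993).
2. G. Alessandrini, Strong unique continuation for general elliptic equations in 2D, *J. Math. Anal. Appl.* 386 (2012).
3. H. Ammari, S. Barandun, J. Qiu and A. Uhlmann, Long-range interactions and Anderson localisation for one-dimensional high-contrast resonator chain, arXiv:2607.04971.
4. H. Ammari, B. Fitzpatrick, E. O. Hiltunen and S. Yu, Subwavelength localized modes for acoustic waves in bubbly crystals with a defect, arXiv:1804.00756.
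5. H. Ammari, X. Fu, W. Jing, J. Qiu and A. Uhlmann, Anderson localisation in infinite and finite resonator crystals with long-range interactions, arXiv:2611.03286.
6. H. Ammari, E. O. Hiltunen and S. Yu, Subwavelength guided modes for acoustic waves in bubbly crystals with a line defect, *J. Eur. Math. Soc.* 24 (2022).
7. H. Ammari and J. Qiu, Absence of absolutely continuous spectrum for one-dimensional capacitance operators with critical long-range interactions, arXiv:2610.09582.
8. D. Damanik, R. Sims and G. Stolz, Localization for one-dimensional, continuum, Bernoulli–Anderson models, *Duke Math. J.* 114 (2002).
9. H. von Dreifus and A. Klein, A new proof of localization in the Anderson tight binding model, *Comm. Math. Phys.* 124 (1989).
10. A. Elgart, M. Tautenhahn and I. Veselić, Anderson localization for a class of models with a sign-indefinite single-site potential via fractional moment method, *Ann. Henri Poincaré* 12 (2011).
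11. A. Figotin and A. Klein, Localization of classical waves I: acoustic waves, *Comm. Math. Phys.* 180 (1996).
12. I. Goldsheid and G. Margulis, Lyapunov indices of a product of random matrices, *Russian Math. Surveys* 44 (1989).
13. D. Hundertmark, R. Killip, S. Nakamura, P. Stollmann and I. Veselić, Bounds on the spectral shift function and the density of states, *Comm. Math. Phys.* 262 (2006).
14. V. Jakšić and S. Molchanov, On the surface spectrum in dimension two, *Helv. Phys. Acta* 71 (1998).
15. W. Kirsch and S. Warzel, Anderson localization and Lifshits tails for random surface potentials, *J. Funct. Anal.* 230 (2006).
16. A. Klein, A. Koines and M. Seifert, Generalized eigenfunctions for waves in inhomogeneous media, *J. Funct. Anal.* 190 (2002).
17. A. Klein, J. Lacroix and A. Speis, Localization for the Anderson model on a strip with singular potentials, *J. Funct. Anal.* 94 (1990).
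18. P. Kuchment, *Floquet Theory for Partial Differential Equations*, Birkhäuser, 1993.
19. C. A. Rosiek et al., Observation of strong backscattering in valley-Hall photonic topological interface modes, *Nature Photonics* 17 (2023).
20. B. Simon and T. Spencer, Trace class perturbations and the absence of absolutely continuous spectra, *Comm. Math. Phys.* 125 (1989).
21. P. Stollmann, *Caught by Disorder*, Birkhäuser, 2001.
22. J. Topolancik, B. Ilic and F. Vollmer, Experimental observation of strong photon localization in disordered photonic crystal waveguides, *Phys. Rev. Lett.* 99 (2007).
23. S. Wilcox, L. C. Botten, R. C. McPhedran, C. G. Poulton and C. M. de Sterke, Modeling of defect modes in photonic crystals using the fictitious source superposition method, *Phys. Rev. E* 71 (2005).
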